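\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\re}{Re}
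\DeclareMathOperator{\im}{Im}

\title[The Thomas--Yau problem in Calabi--Yau hypersurfaces]{On the Thomas--Yau problem for Lagrangian spheres in Calabi--Yau hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a Lagrangian homology sphere $L$ in a smooth Calabi--Yau hypersurface of dimension at least three is homologous to a finite sum of special Lagrangian integral cycles. Their phases lie in the range of the Lagrangian angle of $L$, and their total volume is at most that of $L$. The cycles are long time limits of an elliptic regularization of Lagrangian mean curvature flow, which we solve as an obstacle problem for sheaves.
\end{abstract}
\maketitle

\section{Introduction}

Thomas and Yau \cite{TY} proposed to construct special Lagrangian submanifolds by mean curvature flow. Huang \cite{H} carried this out for the boundary value problem of Brendle and Warren \cite{BW}, where the flow of a convex gradient graph stays smooth and converges. There, as in \cite{SW}, the estimates come from convexity. In general singularities form \cite{N}. Joyce \cite{J} conjectured that a graded Lagrangian with unobstructed Floer theory can still be flowed through its singularities, and that it converges to a finite sum of special Lagrangian integral currents. The aim of this paper is to prove that such a sum exists for homology spheres in Calabi--Yau hypersurfaces.

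We recall the closest work. In complex dimension two there are results of Lotay and Oliveira \cite{LO} under circle symmetry, and of Stoppa \cite{St} for certain spheres in K3 surfaces. In higher dimensions, Hein and Sun \cite{HS} found special Lagrangian vanishing cycles near nodal degenerations. Y.~Li \cite{Li} set up a variational program for exact Lagrangians and described the difficulties that remain. Kapota and Solomon \cite{KaS} reduce the construction of a stability condition to geometric conjectures. Haiden, Katzarkov, Kontsevich and Pandit \cite{HKKP} conjecture a description of semistable objects by constructible sheaves of small phase amplitude. The following theorem assumes no symmetry, degeneration or bound on the angle.

\begin{theorem}\label{main}
Let $X\subset\C\mathbb P^{n+1}$, $n\ge3$, be a smooth hypersurface of degree $n+2$, with a Ricci-flat K\"ahler form $\omega$ and a holomorphic volume form $\Omega$ of comass one. Let $L\subset X$ be a closed connected embedded Lagrangian with $H_1(L;\Z)=0$ and $H^2(L;\Z/2)=0$. Orient $L$ and write $\Omega|_L=e^{i\theta_L}\,d\mathrm{vol}$. Then there are $N\ge0$, numbers
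$$\max\theta_L\ge\theta_1>\dots>\theta_N\ge\min\theta_L,$$
and nonzero integral cycles $S_j$ calibrated by $\re(e^{-i\theta_j}\Omega)$, such that
$$[L]=\sum_{j=1}^N[S_j]\quad\text{in }H_n(X;\Z),\qquad \sum_{j=1}^N\mathbf M(S_j)\le\Vol(L).$$
\end{theorem}

The theorem applies to every Lagrangian sphere in every smooth quintic threefold. Thomas and Yau formulated their conjecture by excluding decompositions, either through the range of $\theta_L$ or through the volume of $L$. We obtain existence under a condition of this kind.

\begin{corollary}\label{cor}
\textup{(1)} Suppose that $[L]\ne0$ has no decomposition as above with $N\geq2$. This holds, for example, if $\Vol(L)$ is less than twice the least mass of a homologically nontrivial $n$-cycle. Then $[L]$ contains a special Lagrangian integral cycle.

\textup{(2)} If $n$ is odd, special Lagrangian integral cycles generate $H_n(X;\Z)$.
\end{corollary}

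\begin{remark}
This is the homological part of Joyce's prediction. We do not prove that the $S_j$ are smooth or define objects of the Fukaya category, and we do not construct a flow with surgeries.
\end{remark}

The proof replaces the flow in $X$ by a translating soliton in $X\times\C$, following Ilmanen \cite{Il}. The soliton is produced by Perron's method, with sheaves in place of functions. Subsolutions form one half of a t-structure, and the envelope of an obstacle is its truncation. The main work is to show that the envelope has finite volume.

The use of sheaves on a prequantization goes back to Tamarkin \cite{T}; see also \cite{KPS}. Our induction on the dimension is modelled on Liu's construction of stability conditions on products \cite{Liu}. Lemma \ref{basic}(1) is an analogue of the Bayer property (cf.\ \cite{LLL}), and Lemma \ref{unique} of \cite[Lemma 6.4]{Br}. The estimates adapt the classical arguments of Lewy--Stampacchia, Chern--Levine--Nirenberg and Hilbert--Haar. Lemma \ref{current} uses horizontal approximations as in \cite{Y}.

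The plan is as follows. In Section 2 we set up the sheaves and construct the obstacle. Section 3 contains the a priori estimates. In Section 4 we construct the t-structure in flat space, and in Section 5 we prove the main result.

\section{The sheaf model and the existence of the obstacle}

Throughout, $k=\Z/2$, and a sheaf is an object of the unbounded derived $\infty$-category of sheaves of $k$-vector spaces. Its microsupport is $ss(F)\subset S^*N$. We use the calculus of \cite{KS} and four quoted facts.

\smallskip
\noindent(A) (\cite{GKS}, \cite[\S3]{Kuo}.) A compactly supported contact isotopy $\psi_s$ of $S^*N$ acts on sheaves by equivalences, which depend only on its homotopy class. The $\psi_sF$ are the slices of the unique sheaf on $N\times\R$ that extends $F$ and whose microsupport is the movie of $ss(F)$. So only the isotopy along $ss(F)$ matters. A nonnegative Hamiltonian gives continuation maps $F\to\psi_sF$, compatible with composition and homotopy. Their cones have microsupport in the support of the Hamiltonian, and $\psi_sF=\operatorname{colim}_{s'<s}\psi_{s'}F$.

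\noindent(B) (\cite{Ike}, \cite[\S4]{KL}.) For compactly supported $F,G$, the complex $\Hom^*(F,\psi_sG)$ is constant while the microsupports are disjoint. Suppose that $\psi$ is positive, and that at one time they meet cleanly in a connected manifold $C$ along which $F$ and $G$ are simple. Then the cone of the continuation map across this time is $H^*(C;k)$, shifted by the Maslov index.

\noindent(C) (\cite[Parts 10, 11]{G}, \cite[\S4]{KL}.) For a closed Legendrian with zero Maslov class, there is a compactly supported simple sheaf whose microsupport is the Legendrian together with a small Reeb push-off.

\noindent(D) (\cite{Zh}.) Sheaves on $N\times\R$ with microsupport in $Z\times T^*\R$, for $Z\subset T^*N$ closed and conic, are the sheaves on $\R$ with values in sheaves microsupported in $Z$.
\smallskip

Suppose that a circle bundle $P\to Y$, with a contact connection form of period one, is an open contact submanifold of $S^*N$, where $N$ is connected and noncompact. For compact $K\subset Y$ let $\cD_K$ be the presentable category of compactly supported sheaves with microsupport over $K$, and let $\cD=\bigcup_K\cD_K$. A Hamiltonian $h$ on $Y$, possibly time dependent, acts by its time-one map $\phi_h$. Constants act by the Reeb flow $T_c$, with continuation maps $T^c:F\to T_cF$. We write $F/T^c$ for the cone, and often suppress $T_c$.

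Two objects are \emph{$\eta$-interleaved} if there are maps $F\to T_\eta G$ and $G\to T_\eta F$ whose composites are $T^{2\eta}$. Thus $\phi_hF$ and $\phi_{h'}F$ are $\|h-h'\|_\infty$-interleaved. An object killed by every $T^\eta$ is zero. For $h\le h'$ put
$$Q_F(h,h')=\cone(\phi_hF\to\phi_{h'}F).$$
Objects $F,G$ lying over disjoint sets are orthogonal. Indeed, $\Hom^*(F,T_{-c}G)$ is constant by (B), and $\lim_cT_{-c}G=0$, because an object with invertible maps $T^c$ has empty microsupport. Hence an object lying over a set of displacement energy less than $a$ is killed by $T^a$.

The flat model is $Y=\C^m$, $z=x+iy$, $N=\R^m\times\R/\Z$, with contact form $dt-y\,dx$. We denote its categories by $\cT_K$ and $\cT=\cT^m$. The group $\widetilde{Sp}(2m,\R)$ and the translations act on $\cT$. Let $R_j(\alpha)$ be the flow $z_j\mapsto e^{i\alpha}z_j$ of $|z_j|^2/2$. Then $R_j(-\pi/2)$ is the Fourier transform, with slices $\Gamma(\R_{x_j},\phi_{-\xi x_j}F)$, and $R_j(\pi)$ is the reflection in $x_j$ followed by $[1]$. For $h_s=\int e^{i\xi\cdot z}\hat h_s\,d\xi$ put
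$$\|h\|_*=\sup_s\int|\xi|^2|\hat h_s|\,d\xi .$$
This norm bounds the Hessian and is invariant under $h\mapsto r^2h(\cdot/r)$.

For Lipschitz functions $u\le u'$ that agree outside a compact set, the \emph{lens} $W(u,u')\in\cT$ is the direct image of $k_{\{u\le t<u'\}}$. Let $\cC$ be the thick subcategory generated by smooth lenses and piecewise linear (PL) lenses. An object is \emph{tame} if every $T^\eta$ on it factors through $\cC$.

A slice $F_x$ is a sheaf on the circle killed by some $T^a$. Such sheaves form the category $\cT^0$. For each $\eta$, such a sheaf is $\eta$-interleaved with a direct sum of shifted \emph{bars} $k_{[b,b')}$. To see this, restrict to a fine cyclic subdivision and decompose the resulting nilpotent quiver representation. Convolution in $t$ is denoted by $*$.

\begin{lemma}\label{gen}
Fix a compact set $K\subset\C^m$ and $\eta>0$.

\textup{(1)} There are finitely many points $x_i$ and PL lenses $W_i$ with the following property. Every $F\in\cT_K$ is a retract of an iterated extension of $J=J(m)$ objects, each $\eta$-interleaved with a sum of some of the $F_{x_i}*W_i$.

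\textup{(2)} Every $F\in\cT_K$ is a retract of a filtered colimit in $\cC\cap\cT_{K'}$, where $K'$ depends only on $K$.

\textup{(3)} A map from a tame object to a filtered colimit in $\cT_K$ factors through one of its terms after composition with $T^\eta$.
\end{lemma}

\begin{proof}
Let $T^a$ kill $\cT_K$, and let $h(x)\geq0$ be PL and equal to $a$ near all the supports. Then $F$ is a retract of $F/T^a=F*W(0,h)$. Split $h$ into $J$ sums of PL bumps with small disjoint supports. Over a convex set of diameter $\ep$, $F$ is $C\ep$-interleaved with a constant family. This gives (1).

By \cite[5.2.3]{KS}, $F$ is a filtered colimit of finite complexes of sheaves $k_{\{t<u\}}$ with $u$ PL and uniformly Lipschitz. Convolving with $W(0,h)$ gives (2). For a lens $W$, the functor $\Hom^*(W,\cdot)$ is interleaved with sections over compact sets, and these commute with colimits. This gives (3).
\end{proof}

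By (1), $F$ is tame if and only if each $F_x$ has finitely many bars longer than $\eta$, for each $\eta$. If no $F_x$ has such a bar, then $T^{C\eta}$ kills $F$. Hamiltonian diffeomorphisms preserve tameness.

We turn to $X$. Since $b_2(X)=1$, we may scale $\omega$ into the hyperplane class. By Moser's theorem its prequantization $(V,\alpha)$ is the link of the affine cone over $X$, which is simply connected. Put
$$m=n+1,\qquad Y=X\times\C,\qquad \Omega_Y=dz\wedge\Omega,\qquad P=(V\times\C,\ \alpha-y\,dx).$$
Fix a smooth family of strict contact embeddings $B_{r_0}\times\R/\Z\to P$ that cover Darboux charts. We index them by their derivatives at the origin, which are the special unitary frames at the points of $P$, and we take the family invariant under translations of $\C$. We call them \emph{charts}.

\begin{lemma}\label{charts}
$P$ is an open contact submanifold of $S^*\R^{m+1}$. For small $r_0$, each chart identifies $\cT_{B_{r_0}}$ with the part of $\cD$ over its image, compatibly with Hamiltonians. Suppose that the ball $B_r$ of one chart meets the ball $B_\rho$ of another, where $r,\rho\ll r_0$. Then the transition functor on $\cT_{B_r}$ is composed of a translation, some $T_c$, an element of $SU(m)$, and some $\phi_h$ with $\|h\|_*\le C(r+\rho)$.
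\end{lemma}

\begin{proof}
Let $X=\{\mathbf p=0\}$. A large piece $W$ of the Milnor fibre $\{\mathbf p=1\}$ is a Liouville domain with contact boundary $V$. Radial projection embeds $W$ in $S^{2m+1}$, and a rescaled standard contact form restricts to its Liouville form $\lambda$. The Reeb flow then embeds $(W\times(-\eta,\eta),\lambda+dt)$. This contains
$$\bigl(V\times(0,r_1)\times(-\eta,\eta),\ r(\alpha+r^{-1}dt)\bigr).$$
The rectangle has infinite area for $d(r^{-1}dt)$, so it is symplectomorphic to $\C$. Correcting the primitive by the Reeb flow of $V$, we embed $P$ in $S^{2m+1}\setminus\mathrm{pt}=J^1\R^m\subset S^*\R^{m+1}$.

An embedding of $\R^m\times\R/\Z$ in $\R^{m+1}$ gives a contact embedding $j$ of $B_{r_0}\times\R/\Z$, and identifies $\cT_{B_{r_0}}$ with the compactly supported sheaves microsupported in the image. Compare $j$ with one chart. Their core circles are transversely isotopic by Gromov's $h$-principle \cite[12.3.1]{EM}, since $S^*\R^{m+1}$ is simply connected. Both framings have Maslov index zero: for $j$ the framing is real, and for the chart it is special unitary and $P$ is simply connected. By the contact neighbourhood theorem, an ambient contact isotopy carries $j$ to the chart for small $r_0$. Now (A) gives the identification for this chart.

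Transport it to the other charts along paths of frames. The frame bundle is simply connected, so the result does not depend on the path. For nearby charts use a path in $SU(m)$, a Reeb segment and a short path. Taylor's formula and a cutoff at scale $r$ give the bound on $h$.
\end{proof}

Let $F$ be simple along a smooth Legendrian with one sheet over a small ball. In a chart, for small $h\le h'$, we have $Q_F(h,h')=gW$. Here $W$ is a lens between functions with small Hessians, and $g\in\widetilde U(m)$. The real number $\arg\det g$ is the \emph{phase} of $F$ at the centre. It is a continuous lift of the Lagrangian angle, and $[1]$ increases it by $\pi$. The Maslov index in (B) depends only on the tangent planes and the phases.

As $H_1(L;\Z)=0$, $L$ lifts to a Legendrian $\Lambda\subset V$. For a function $u$ on $\R$ put $\Lambda_u=\{(T_{u(x)}\lambda,\,x+iu'(x)):\lambda\in\Lambda,\ x\in\R\}$.

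\begin{proposition}\label{obstacle}
Let $u\ge0$ be smooth and positive exactly on a bounded interval $I$. Suppose that $u$ has a single critical point in $I$, that it is nondegenerate, and that $2\max u\notin\Z$. Then there is $E\in\cD$ whose microsupport is the part of $\Lambda_u\cup\Lambda_{-u}$ over $\bar I$. Over $I$ it is simple, with phases $\theta_L+\arctan u''$ on $\Lambda_u$ and $\theta_L-\arctan u''+\pi$ on $\Lambda_{-u}$. It is a finite iterated cone of sheaves that are simple along closed smooth Legendrians.
\end{proposition}

\begin{proof}
We construct $E$ for the pair $\Lambda_w,\Lambda_0$ with $w=2u$, and then apply $\phi_{-u}$. All intermediate functions $w$ will have the same unique critical point, and will agree near $\partial I$.

Choose a thin figure eight of zero signed area in $\C$ that contains $\bar I$. Its product with $\Lambda$ lifts to a closed Legendrian with zero Maslov class. Let $G$ be given by (C), shifted to have phase $\theta_L$ over $I$. For very small $w$, push $\Lambda_0$ to $\Lambda_w$ by a nonnegative isotopy $\psi$ supported near this part of $ss(G)$, and put $E=\cone(G\to\psi G)$. By isotopy extension we can increase $w$ as long as $\max w$ does not cross an integer $j$.

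Suppose that $\max w=j-\eta$ with $\eta$ small. Let $b\geq0$ be a nonincreasing function of $j-w$, equal to $2\eta$ where $j-w\le2\eta$ and to $0$ where $j-w\ge3\eta$. Move $\Lambda_0=\Lambda_j$ to $\Lambda_{j+b}$, and then move $\Lambda_w$ to $\Lambda_{w+b}$. The two Legendrians do not meet during these moves. We get a nonnegative isotopy $\psi$ and a triangle
$$e'[1]\to\cone(E\to\psi E)\to e\to e'[2].$$
Here $e$ and $e'$ have the microsupports and the phases of the lenses $W(w,w+b)$ and $W(j,j+b)$ in $J^1(L\times\R)$.

For $0\le c\le\frac12$, the microsupports of $e$ and $T_ce'$ meet only at $c=\eta$, cleanly along a copy of $L$. Also $T^{1/4}$ kills $e'$, since $e'$ lies over a small disc in $\C$. By (B), $\Hom^*(e,e')$ is a shift of $H^*(L;k)$. The shift is the same as for the two model lenses. There it is zero, because their overlap is closed in the first lens and open in the second. Thus $\Hom(e,e'[2])=H^2(L;k)=0$, and the triangle splits.

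Let $E'$ be the fibre of the resulting map $\psi E\to e'[1]$. It is also an extension of $e$ by $E$. Intersecting the two resulting bounds on $ss(E')$ leaves $\Lambda_{w+b}\cup\Lambda_0$, and the phases are as required. Since $\max(w+b)=j+\eta$, we have crossed the integer.
\end{proof}

\section{Preliminary results}

For $g\in\widetilde{Sp}(2m,\R)$ and tame $F\in\cT$ put
$$\ell_g(F)=\int\dim(g^{-1}F)_{(x,t)}\,dx\,dt,\qquad D_g=(g^{-1})^*(dx_1\wedge\dots\wedge dx_m).$$
Define $\chi_g$ in the same way with the Euler characteristic. The microlocal Morse lemma and the area formula give
\begin{equation}\label{morse}
\ell_g(Q_F(h,h'))\le C_g\|h'-h\|_\infty
\end{equation}
for $\|h\|_*,\|h'\|_*\le1$, if $F\in\cC$ or if $F$ is the sheaf $E$ read in a chart. Where $F$ is simple along a smooth Legendrian, oriented by its phase, they also give
\begin{equation}\label{euler}
\chi_g(Q_F(0,h))=\int_0^1\int_{\phi_{sh}ss(F)}hD_g\,ds
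\end{equation}
for time independent $h\geq0$.

For a t-structure we write $\cU$ for the objects in degrees $\le0$, $\cV$ for those in degrees $\ge1$, and $\cA$ for the heart. In $\cA$, $T^\eta F$ denotes the image of $T^\eta$.

\begin{definition}
A \emph{measured t-structure} on $\cT$ is a t-structure together with a length $\ell$, both invariant under translations and the $T_c$, such that:

(i) truncations preserve tameness and each $\cT_K$ with $K$ compact and convex, and they commute with filtered colimits in $\cT_K$;

(ii) $\ell$ is an additive function from the tame objects of $\cA$ to $[0,\infty]$, and $\ell(F)=\sup_{\eta>0}\ell(T^\eta F)$;

(iii) put $\ell(F)=\sum\ell(H^jF)$ and $\chi(F)=\sum(-1)^j\ell(H^jF)$. For some finite set of $g$ we have $\ell\le C\sum\ell_g$, and $\chi=\sum c_g\chi_g$ whenever these $\ell_g$ are finite. The \emph{form} $D=\sum c_gD_g$ is nonzero.
\end{definition}

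The standard t-structure with $\ell_{\mathrm{id}}$ is an example. We write $\ell_\eta(F)=\sum\ell(T^\eta H^jF)$. If $\ell(F)<\infty$, then $\ell(F/T^\eta)=2(\ell(F)-\ell_\eta(F))$ tends to zero with $\eta$. We need two formal observations.

\emph{Interlacing.} Two t-structures interlace if, up to a shift, $\cU[1]\subset\cU'\subset\cU$. The long exact sequence then shows that $\ell'(F)=\ell'(\tau_{\le0}F)+\ell'(\tau_{>0}F)$. The same holds with the roles exchanged.

\emph{Extension of lengths.} Let $\cE\supset\cC$ be a triangulated category of tame objects, preserved by translations, the $T_c$ and truncations. Let $d\ge0$ be finite, invariant and additive on $\cE\cap\cA$, with $d(T^\eta F)\to d(F)$. Then $d$ has a unique extension satisfying (ii). Indeed, a tame $F\in\cA$ is $\eta$-interleaved with some $F_\eta\in\cE\cap\cA$: factor $T^\eta$ twice, as $G\to F\to G'$, and take the image of $H^0G\to H^0G'$. Put $\ell(F)=\lim_{\eta'\to0}\lim_{\eta\to0}d(T^{\eta'}F_\eta)$. Additivity follows from the inequalities
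$$d(T^{2\eta}G)\le d(T^\eta G')+d(T^\eta G'')\le d(T^\eta G)$$
for exact sequences $0\to G'\to G\to G''\to0$.

\begin{lemma}\label{half}
Let the truncations of a t-structure on $\cT_K$ commute with filtered colimits. Then $\cT_K$-valued sheaves on an interval have a stalkwise t-structure. Its truncations preserve the condition that the microsupport has a given sign in the direction of the interval. Consequently, if a t-structure on a union of such categories is invariant under the $T_c$ and the flow of a function $q$, its truncations preserve the condition $q\le c$ on the microsupport.
\end{lemma}

\begin{proof}
Truncate the sections and sheafify. The sign condition says that the sheaf is associated with a presheaf whose value on $(a,b)$ depends only on $b$, or only on $a$ \cite[5.2.3]{KS}. Truncation preserves this. For the last assertion apply this to the family $\phi_{s(q-c)}F$, using (A) and (D).
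\end{proof}

\begin{lemma}\label{basic}
A measured t-structure has the following properties.

\textup{(1)} $R_j(\alpha)\cU\subset\cU$ for $\alpha\ge0$. If $\|h\|_*\le\delta$, then $R_1(\delta)\cdots R_m(\delta)\phi_h\,\cU\subset\cU$.

\textup{(2)} If $F\in\cT_K$ is tame, each $F_x$ has at most $C(K,\eta)\ell(F)$ bars longer than $\eta$. In particular $T^\eta$ kills $F$ if $\ell(F)$ is small enough, and $\ell(F)=0$ implies $F=0$.

\textup{(3)} Subobjects and quotients of tame objects of $\cA$ are tame. A monotone sequence in $\cT_K$ of subobjects of an object of finite length converges to its union or intersection in the interleaving distance.
\end{lemma}

\begin{proof}
Let $F_a$, for $a$ in a compact interval $I$, be a Lipschitz family of translates of $F$. Divide $I$ into short closed intervals $I_j$ with endpoints $a_j$. There is a triangle
\begin{equation}\label{cech}
\bigoplus\Gamma(I_j,F_\bullet)\to\bigoplus F_{a_j}\to\Gamma_c(I^\circ,F_\bullet)[1],
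\end{equation}
and a similar one for $\Gamma(I,F_\bullet)$. Each $\Gamma(I_j,F_\bullet)$ is $\eta$-interleaved with $F_{a_j}$, where $\eta$ tends to zero with the mesh. If $g(x_1)=\sup_{a\in I}(ax_1-g^*(a))$ on the support of $F$, then
$$\phi_gF=\Gamma_c(I^\circ,\phi_{ax_1-g^*(a)}F)[1],$$
because the sets $\{a\in I^\circ:t<ax_1-g^*(a)\}$ are open intervals. For concave $g$ there is a corresponding formula with $\Gamma(I,\cdot)$.

(1) If $F\in\cU$ and $g$ is convex, \eqref{cech} shows that every $T^\eta$ kills $\tau_{>0}\phi_gF$. So $\phi_g\cU\subset\cU$. By conjugation this holds for a convex function of any real linear form. By Trotter's formula and interleaving, it holds for locally uniform limits of sums of such functions. These include $|z_j|^2$. They also include $h+\delta|z|^2/2$, since $\cos(\xi\cdot z+b)+(\xi\cdot z)^2/2$ is convex.

(2) Call a functor $\Phi$ \emph{controlled} if for all $K,\eta$ there are $C,\eta'>0$ with $\ell_\eta(\Phi F)\le C\ell_{\eta'}(F)$ on tame objects of $\cT_K$. Controlled functors are closed under cones, composition and uniform limits in the interleaving distance. Translations are controlled. By \eqref{cech} so are their integrals over intervals, and hence so is $\phi_u$ for every Lipschitz $u(x)$.

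Integrating the $x$-translates of $G$ over a large cube gives the constant family $\Gamma(\R^m,G)$ on a given ball. So $G\mapsto\Gamma(\R^m,G)*W$ is controlled for each lens $W$. Taking $G=\phi_{C|x-x_0|}F$, we see that $F\mapsto F_{x_0}*W$ is controlled, uniformly in $x_0$.

By \eqref{euler} there is a smooth lens $W$ of height less than $\eta/2$ with $\chi(W)\ne0$. Then $\ell_{\eta'}(W)>0$ for small $\eta'$. The convolution of $W$ with a bar longer than $\eta/2$ has a shifted translate of $W$ as a summand. So if $F_{x_0}$ has $j$ bars longer than $\eta$, then $j\ell_{\eta'}(W)\le\ell_{\eta'/2}(F_{x_0}*W)\le C\ell(F)$.

(3) In a monotone family of tame subobjects the lengths converge, so the successive quotients are eventually killed by $T^\eta$, by (2). By Lemma \ref{gen}(2), any subobject is a directed union of tame ones in a fixed $\cT_{K'}$. This proves the assertions for objects of finite length. For general tame $F$, apply them to $T^\eta F$.
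\end{proof}

The constant in (2) depends only on $K$, $\eta$ and the data in (iii). It is the same if the period of $t$ is any number $\ge1$. So (2) may be applied after the dilation $(z,t)\mapsto(z/r,t/r^2)$, which multiplies lengths by $r^{-m-2}$.

\begin{lemma}\label{unique}
Let two measured t-structures satisfy $\cU[1]\subset\cU'$ and $\cU'[1]\subset\cU$. Suppose that both preserve a category $\cE$ as above, on which their lengths are finite and $\chi=\chi'$. Then they are equal.
\end{lemma}

\begin{proof}
Let $B\in\cE\cap\cV'$ and $N=\tau_{\le0}B$. Since $(\tau_{>0}B)[-1]\in\cV[-1]\subset\cV'$, we have $N\in\cU\cap\cV'$. Hence $N\in\cA\cap\cA'[-1]$, and $\ell(N)=\chi(N)=-\ell'(N)$. So $N=0$. Lemma \ref{gen}(2) now gives $\cV'\subset\cV$, and the reverse inclusion follows by symmetry. The lengths agree by uniqueness of their extension.
\end{proof}

\begin{lemma}\label{pencil}
Let $\ft'$ be a measured t-structure on $\cT^{m-1}$, or the standard one if $m=1$. Testing it on the slices $F_{x_m}$ defines a measured t-structure $\fp$ on $\cT^m$, with length $\int\ell'(F_{x_m})\,dx_m$ and form $D'\wedge dx_m$. Let $\ell_\alpha,\chi_\alpha$ belong to $R_m(\alpha)\fp$. If $\ell_0(F)$ and $\ell_{\pi/2}(F)$ are finite, then so is every $\ell_\alpha(F)$, and
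$$\chi_\alpha(F)=\cos\alpha\,\chi_0(F)+\sin\alpha\,\chi_{\pi/2}(F).$$
\end{lemma}

\begin{proof}
The first assertion follows from (D) and Lemma \ref{half}, applied to $\phi_{\pm Cx_m}F$ to keep the bound on $y_m$. Write $x=x_m$. We have $\ell_{\pi/2}(F)=\int\ell'(\Gamma(\R,\phi_{\xi x}F))\,d\xi$. We claim that for $g=c\max(x,0)$,
\begin{equation}\label{kink}
|\ell_{\pi/2}(\phi_gF)-\ell_{\pi/2}(F)|\le|c|\,\ell'(F_0),\qquad \chi_{\pi/2}(\phi_gF)=\chi_{\pi/2}(F)+c\chi'(F_0).
\end{equation}
Let $\Gamma^\pm_\xi=\Gamma_c(\{\pm x>0\},\phi_{\xi x}F)$, and let $K^\pm_\xi\subset H^*F_0$ be the kernel of the connecting map to $\Gamma^\pm_\xi[1]$. Then $\Gamma(\R,\phi_{\xi x+g}F)$ has length
$$\ell'(\Gamma^-_\xi)+\ell'(\Gamma^+_{\xi+c})-\ell'(F_0)+2\ell'(K^-_\xi\cap K^+_{\xi+c}).$$
We have $\Gamma^+_\xi=F_0[-1]$ for $\xi\ll0$ and $\Gamma^+_\xi=0$ for $\xi\gg0$. By the continuation maps, $K^+_\xi$ increases from $0$ to $H^*F_0$. For $c>0$ the integral of the second term therefore changes by $-c\ell'(F_0)$, and that of the last term by a number in $[0,2c\ell'(F_0)]$. The case $c<0$ and the Euler characteristic are treated in the same way. This proves \eqref{kink}.

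Now let $g=cx^2/2$. Interpolate $g$ linearly on a fine grid, apply \eqref{kink} at each node, and average over the position of the grid. Lengths are lower semicontinuous under interleaving, so $\ell_{\pi/2}(\phi_gF)\le\ell_{\pi/2}(F)+|c|\ell_0(F)$. The same bounds hold for $F/T^\eta$, whose lengths tend to zero. If $G\to G'\to G$ is an interleaving by $T^\eta$, then
\begin{equation}\label{chicont}
|\chi(G)-\chi(G')|\le\ell(G/T^\eta)+\ell(G'/T^\eta).
\end{equation}
So the Euler characteristics converge, and $\chi_{\pi/2}(\phi_gF)=\chi_{\pi/2}(F)+c\chi_0(F)$. Take $c=\cot\alpha$ and multiply by $\sin\alpha$.
\end{proof}

We come to the volume estimate. Fix a measured t-structure. Let $F$ be an object of $\cT$, or an object of $\cD$ read in a chart, and write $Q=Q_F$. We say that $F$ has \emph{bounded defect} on a ball $B$ if there are $c,C>0$ with the following property. For all $h\le h'$ supported in $B$ with $\|h\|_*,\|h'\|_*\le c$, we have $Q(h,h')\in\cU$, and $\tau_{<0}Q(h,h')$ is tame of length at most $C\|h'-h\|_\infty$.

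For a lens $W$, the groups $\Hom^*(T_cW,F)$ form an object $\langle W,F\rangle$ of $\cT^0$. The number of bars of $M\in\cT^0$ is $\#M=\sup_\ep\ell(M/T^\ep)/2\ep$.

\begin{lemma}\label{volume}
Let $F$ have bounded defect on $B$, and let $B''\Subset B'\Subset B$. Let $0\le\beta\le1$ be supported in $B$ and equal to one near $B'$, and let $10\eta\|\beta\|_*\le c$. Suppose that $T^{\eta/2}$ on $Q(-2\eta\beta,2\eta\beta)$ factors through a tame object.

\textup{(1)} $Q(h,h')$ is tame of finite length if $h\le h'$ are supported in $B'$, with $|h|,|h'|\le\eta$ and $\|h\|_*,\|h'\|_*\le c/2$. It is zero if the defect and this map $T^{\eta/2}$ are zero.

\textup{(2)} Let $W_\xi$ be a measurable family of lenses with microsupport over $B''$. Assume that their defining functions have uniformly bounded Hessians, or are PL with boundedly many pieces near each point. Assume also that the set of $\xi$ for which $ss(W_\xi)$ meets a given ball of small radius $\rho$ has measure at most $A\rho^m$. Then
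$$\int\#\langle W_\xi,F\rangle\,d\xi\le CA.$$

\textup{(3)} For each $g$, \eqref{morse} holds for $h,h'$ supported in $B''$ with sufficiently small norms $\|\cdot\|_*$.

If $F\in\cT_{B''}$, the conditions on supports in \textup{(2)} and \textup{(3)} can be dropped.
\end{lemma}

\begin{proof}
(1) Work in $\cA$ modulo tame objects of finite length, or in $\cA$ itself if the defect is zero. There $H^0Q$ takes each chain $h_0\le h_1\le h_2$ to a short exact sequence. The map $T^\eta$ vanishes on $H^0Q(-2\eta\beta,2\eta\beta)$, and so on its subobject $H^0Q(-2\eta\beta,h'+\eta\beta)$. On this subobject, $T^\eta$ has image in $H^0Q(-2\eta\beta,h')$. Its further composite to $H^0Q(h,h')$ is the quotient map onto
$$H^0Q(h+\eta\beta,h'+\eta\beta)\cong T_\eta H^0Q(h,h').$$
Hence the last object is zero.

(2) Choose cutoffs $\beta''\le\beta'$ supported in $B'$, with $\beta''=1$ near $B''$ and $\beta'=1$ near the support of $\beta''$. The defect bound gives $\chi(Q(h,h'))\ge-C\|h'-h\|_\infty$. Therefore
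$$\chi(Q(0,\ep\beta''))=\chi(Q(j\ep\beta',j\ep\beta'+\ep\beta''))\le\chi(Q(j\ep\beta',(j+1)\ep\beta'))+C\ep.$$
Sum over $0\le j<\eta'/\ep$ for a small fixed $\eta'$. By (1) and the defect bound the sum on the right is bounded, so $\chi(Q(0,\ep\beta''))\le C\ep$.

Take a periodic partition of unity at scale $r=C_1\sqrt\ep$, consisting of $J$ sums of bumps with separated supports. For large $C_1$, its partial sums multiplied by $\ep\beta''$ have small norm $\|\cdot\|_*$. So $Q(0,\ep\beta'')$ is an extension of $J$ direct sums of objects $Q_\nu$, each lying over a ball $B_\nu$ of radius $Cr$. Additivity of $\chi$ and the defect bound give
\begin{equation}\label{pieces}
\sum_\nu\ell(Q_\nu)\le C\ep.
\end{equation}

Dilate $Q_\nu$ to unit size. By Lemmas \ref{gen}(1) and \ref{basic}(2), up to small interleavings it is built from fixed PL lenses convolved with long bars, and the number of these bars is bounded by a constant times its length. The pairing of the dilated $W_\xi$ with each fixed lens has boundedly many long bars. This is because its defining functions are uniformly close, on the unit scale, to PL functions with boundedly many pieces. Scaling back,
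$$\ell_{\ep/2J}\langle W_\xi,Q_\nu\rangle\le C\ep^{-m/2}\ell(Q_\nu),$$
and the pairing vanishes unless $ss(W_\xi)$ meets $B_\nu$. Put $M_\xi=\langle W_\xi,F\rangle$, so that $M_\xi/T^\ep=\langle W_\xi,Q(0,\ep\beta'')\rangle$. By \eqref{pieces},
$$\int\bigl(\ell_{\ep/2}(M_\xi)-\ell_\ep(M_\xi)\bigr)d\xi\le\int\ell_{\ep/2}(M_\xi/T^\ep)\,d\xi\le CA\ep.$$
Summing over the scales $2^{-j}\ep$ gives $\int\ell(M_\xi/T^\ep)\,d\xi\le CA\ep$. Let $\ep\to0$.

(3) Change the linear coordinates, and the t-structure with them, so that the planes $P_\xi=g\{x=\xi\}$ are graphs. The slice of $g^{-1}Q(h,h')$ at $\xi$ is, up to a shift, the pairing of $F$ with the lens between $\phi_{h'}^{-1}P_\xi$ and $\phi_h^{-1}P_\xi$. Its bars have length at most $C\|h'-h\|_\infty$. Apply (2).

Finally, if $F\in\cT_{B''}$ then $Q(0,\ep\beta'')=F/T^\ep$, so the supports play no role.
\end{proof}

\begin{lemma}\label{current}
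Let $F\in\cD$ satisfy the hypotheses of Lemma \ref{volume} near each point of an open set $O\subset Y$. Then there is a unique Lagrangian integral cycle $[F]$ in $O$ such that, in every chart and for every $g$,
\begin{equation}\label{defcur}
\lim_{\ep\to0}\ep^{-1}\chi_g(Q_F(0,\ep h))=[F](hD_g)
\end{equation}
for all $h\geq0$ with small support.
\end{lemma}

\begin{proof}
The forms $D_g$, for $g$ in any open set, span the primitive $m$-forms. So such a set of $g$ already determines a Lagrangian current. We construct the current in one chart, and prove \eqref{defcur} for all planes, from this or another chart, that are graphs in it. Uniqueness then shows that the local currents agree and satisfy \eqref{defcur} in general.

We work in the Heisenberg group $\mathbb H=J^1\R^m$, with its integer lattice $\Gamma$ and its dilations $\delta_r$. For a lens $W$ let $N(W)$ be its Legendrian cycle, and let $e(W)$ be the Euler characteristic of the stalk of $\langle W,F\rangle$ at $0$. By Lemma \ref{volume}(2) it is defined for almost all translates of $W$.

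\emph{Horizontal chains.} Take a finite essential arrangement of nonvertical hyperplanes in $\R^{m+1}$. Consider the set of $(x,t,y)$ such that $y$ lies in the convex hull of the slopes of the hyperplanes through $(x,t)$. This $m$-dimensional complex projects with convex fibres onto the union of the hyperplanes. That union is homotopy equivalent to a wedge of $m$-spheres, one for each bounded chamber. Call a subanalytic chain \emph{horizontal} if it lies in such a complex.

It follows that reduced horizontal cycles of dimension less than $m$ bound horizontal chains. Horizontal $m$-cycles are unique combinations of the cycles of the chambers, viewed as lenses. A PL lens is an iterated extension of its chambers. So, for generic translates, $e$ is an additive function on horizontal $m$-cycles.

\emph{Discrete cycles.} Consider functions that are linear on the standard triangulation of $\R^m$, with integer values at the vertices and second differences at most $M$. Raising one value by one gives an \emph{elementary} lens. There are finitely many of these modulo $\Gamma$. Triangulate $\mathbb H$ equivariantly so that their cycles lie in an $m$-dimensional subcomplex $\Sigma$ of horizontal simplices. By the preceding paragraph there is an equivariant chain map $\gamma$ from the $m$-skeleton to horizontal chains that is the identity on $\Sigma$.

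Let $r^{-1}$ be a large integer and $v\in\mathbb H/\delta_r\Gamma$. Over the ball in question,
$$c(\sigma)=e(v\delta_r\gamma(\partial\sigma))$$
is an integral $(m+1)$-cocycle of the triangulation moved by $v\delta_r$. Let $Z_r$ be the dual cellular $m$-cycle, which is periodic in $t$. Its linking number with $N(W)$ is $e(W)$ whenever $W$ is an extension of elementary lenses moved by $v\delta_r$.

Apply Lemma \ref{volume}(2) to the translates of a fixed PL lens dilated by $r$. Here $A=Cr^m$, and the bars have length at most $Cr^2$. Since $\mathbb H/\delta_r\Gamma$ has volume $r^{2m+2}$, the mean over $v$ of $\sum|c(\sigma)|$ in one period is at most $Cr^{-m}$. So the mean mass of $Z_r$ is bounded. By the Federer--Fleming theorem \cite[4.2.17]{F}, suitable $Z_r$ converge to an integral cycle $Z$. The contact form is $O(r)$ on the cells, so $Z$ is Legendrian. Let $[F]$ be the projection of one period of $Z$.

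\emph{Identification.} Let $W_\xi$ be the smooth lenses from the proof of Lemma \ref{volume}(3) for the pair $0\le h$, and take $M$ large. Round the defining functions of $T_cW_\xi$ to the moved lattice. This gives a lens $W^r_{\xi,c}$ that is an extension of elementary lenses and is $Cr^2$-interleaved with $T_cW_\xi$.

Lemma \ref{volume}(2) applies to the family of the $W^r_{\xi,0}$, indexed by $(\xi,v)$, with bounded $A$. Indeed, a set of $\xi$ of measure $Cr^m$ is relevant to a given ball of radius $\rho\ll r$, and $v\delta_r\Sigma$ passes over that ball with probability $C(\rho/r)^m$. As in \eqref{chicont}, the mean over $v$ of
$$\iint|e(W^r_{\xi,c})-e(T_cW_\xi)|\,dc\,d\xi$$
is therefore $O(r^2)$. We choose the $v$ so that this error tends to zero as well.

Average $Z_r$ over right translations of size a small multiple of $r$. This changes neither its limit nor its linking numbers with cycles in $v\delta_r\Sigma$. Now use the straight homotopy between $N(W^r_{\xi,c})$ and $N(T_cW_\xi)$. Their linking numbers with the averaged cycle differ by at most $C\sum|c(\sigma)|$, summed over the cells within Heisenberg distance $Cr$ of the lens. Each cell occurs for a set of $(\xi,c)$ of measure $Cr^{m+2}$. So this error also integrates to $O(r^2)$.

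Thus $\chi_g(Q(0,h))$ is, with the sign given by the grading, the integral over $(\xi,c)$ of the intersection number of $Z$ with the chain swept out by $\phi_{sh}^{-1}T_cP_\xi$. By the area formula, and since $Z$ is Legendrian, this integral equals
$$\int_0^1[F](\phi_{sh}^*(hD_g))\,ds.$$
The orientation convention is fixed by \eqref{euler}. This gives \eqref{defcur}, for any countable collection of $h,g$ at once. By uniqueness the current does not depend on the collection or on $M$.
\end{proof}

\section{The special Lagrangian t-structure}

\begin{proposition}\label{local}
For each $m\ge1$ there is a measured t-structure $\ft$ on $\cT^m$ with form $\im(dz_1\wedge\dots\wedge dz_m)$ and the following properties. Here $\cU_\theta,\cV_\theta,\cA_\theta,\ell_\theta,\chi_\theta$ belong to $\ft_\theta=R_1(\theta)\ft$.

\textup{(a)} $\ft$ is invariant under $SU(m)$ and the coordinate reflections. In particular $\cU_{\theta+\pi}=\cU_\theta[1]$.

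\textup{(b)} If $\ell_0(F)$ and $\ell_{\pi/2}(F)$ are finite, then so is every $\ell_\theta(F)$, and $\chi_\theta(F)=\cos\theta\,\chi_0(F)+\sin\theta\,\chi_{\pi/2}(F)$.

\textup{(c)} A smooth lens between uniformly convex functions lies in $\cU_0$. One between uniformly concave functions lies in $\cV_0$.
\end{proposition}

In this section the subscripts of $\ell$ and $\chi$ are angles or name a t-structure, unless they are elements $g$ of the symplectic group.

\begin{proof}
For $m=1$, apply $R_1(\pi/2)$ to the standard structure. Then (b) is Lemma \ref{pencil}, and (c) is verified as in Step 4.

Let $m\ge2$, and let $\ft'$ be the structure in the variables $z'=(z_1,\dots,z_{m-1})$. Let $\fp$ be the extension of $\ft'_{-\pi/2}$ given by Lemma \ref{pencil}, and put
$$\fp(\theta,\alpha)=R_1(\theta)R_m(\alpha)\fp,\qquad \fa=\fp(\pi/2,0),\qquad \fb=\fp(0,\pi/2).$$
The classes $\cU$ decrease in both variables, and adding $\pi$ to either variable is the shift $[1]$. So $\fa$ and $\fb$ interlace $\fp$. Their forms add up to
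$$\im dz'\wedge dx_m+\re dz'\wedge dy_m=\im dz.$$
Let $\cE$ consist of the tame objects of finite length for the four structures with $\theta,\alpha\in\{0,\pi/2\}$. By (b) for $\ft'$ and Lemma \ref{pencil}, these objects have finite length for every $\fp(\theta,\alpha)$. Their Euler characteristic is bilinear in $(\cos\theta,\sin\theta)$ and $(\cos\alpha,\sin\alpha)$.

\emph{Step 1: construction.} Call a tame object \emph{finite} if it has finite length for $\fp$, $\fa$ and $\fb$. Put $d=\chi_\fa+\chi_\fb$. Objects of $\cA_\fp$ have $\fa$- and $\fb$-cohomology in degrees $0$ and $1$, and $H^0$ is left exact. So, on the subobjects of a finite $G\in\cA_\fp$, the function $d$ is defined, possibly $-\infty$, and bounded above. It satisfies
$$d(N+N')+d(N\cap N')=d(N)+d(N').$$

Let $\cT^{(\rho)}\subset\cT$ be defined by the conditions $|z'|,|y_m|\le\rho$ on the microsupport if $m\ge3$, and by $|y_1|,|y_2|\le\rho$ if $m=2$. The subobjects of $G$ in $\cT^{(\rho)}$ lie over a fixed compact set. By Lemma \ref{basic}(3), their monotone sequences converge. Along such sequences the lengths of $H^0$ converge, as these are subobjects of objects of finite length, and the lengths of $H^1$ are lower semicontinuous. So $d$ is upper semicontinuous. If $d(N_j)\ge\sup d-2^{-j}$, then $\bigcap_i\sum_{j\ge i}N_j$ maximizes $d$. Sums of maximizers are maximizers, so there is a largest one.

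Consider the torsion class in $\cA_\fp\cap\cT^{(\rho)}$ generated by the finite objects that maximize $d$ among their own subobjects in $\cT^{(\rho)}$. The torsion subobject of a finite $G$ is its largest maximizer. The torsion-free class is closed under filtered colimits, by Lemma \ref{gen}(3). Tilt $\fp$ at this torsion pair, so that the new class $\cU$ consists of the objects of $\cU_\fp$ with torsion $H^0$.

The tilt is invariant under the flows of $\pm y_m$ and of all traceless Hermitian forms in $z'$ if $m\geq3$, and under the flows of $\pm y_1,\pm y_2$ if $m=2$. By Lemma \ref{half}, its truncations preserve upper bounds for these functions. Hence they preserve $\cT^{(\rho')}$ for $\rho'\le\rho$. For $m\ge3$ this uses the forms $|\langle z',e\rangle|^2-|z'|^2/(m-1)$ with $|e|=1$.

The largest maximizer in a finite $G$ is therefore independent of large $\rho$. By Lemma \ref{gen}(2) the same holds for all truncations. We obtain a t-structure $\ft$ on $\cT$ that is invariant under translations and reflections. It satisfies (i) by Lemma \ref{half}. It preserves finite objects, and $d\ge0$ on the finite objects of its heart. Extend $d$ to a length. Then $\chi=d$ and $\ell\le\ell_\fa+\ell_\fb$ on finite objects, so $\ft$ is measured, with form $\im dz$.

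We also have
\begin{equation}\label{order}
\cU_\fa\cap\cU_\fb\subset\cU\ \text{ on tame objects},\qquad \cV_\fa\cap\cV_\fb\subset\cV.
\end{equation}
It suffices to check this in $\cA_\fp$. In the first case, factor $T^\eta$ through a finite object. The image in that object has no $H^1$, and neither have its quotients, so it is finite and torsion. In the second case, the image of a generator of the torsion class has $d\ge0$ and no $H^0$, so it is zero.

By \eqref{order}, $\ft$ interlaces $\fp(\pi/2,\pi/2)$. Thus its truncations preserve $\cE$.

\emph{Step 2: diagonal rotations.} For $0<\alpha<\pi/2$, apply $R_1(\alpha)R_m(-\alpha)$ to $\fa,\fb,\ft$ to get $\tilde\fa,\tilde\fb,\tilde\ft$. By monotonicity, each of $\cU_\fa[1],\cU_\fb[1]$ lies in each of $\cU_{\tilde\fa},\cU_{\tilde\fb}$, and conversely. By \eqref{order}, $\cU[1]\subset\tilde\cU$ and $\tilde\cU[1]\subset\cU$. Both structures preserve $\cE$, and $\chi=\tilde\chi$ there by bilinearity. Lemma \ref{unique} gives $\ft=\tilde\ft$.

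Together with (a) for $\ft'$, this shows that $R_j(\theta)\ft=\ft_\theta$ for all $j$. So Lemma \ref{basic}(1) reads
\begin{equation}\label{bayer}
\phi_h\cU_\theta\subset\cU_{\theta-m\|h\|_*},\qquad\phi_h\cV_\theta\subset\cV_{\theta+m\|h\|_*}.
\end{equation}

\emph{Step 3: proof of} (b). The formula holds on $\cE$. Let $0<\theta<\pi/2$. Let $\cE'$ be the category of tame objects with $\ell_0,\ell_{\pi/2}<\infty$. By interlacing, all $\ft_\theta$ preserve it. By uniqueness of the extension of lengths, it suffices to show that
$$d_\theta=\cos\theta\,\chi_0+\sin\theta\,\chi_{\pi/2}\ge0\quad\text{on }\cE'\cap\cA_\theta.$$
Such an object is an extension of objects $N$ in $\cU_\theta\cap\cV_{\pi/2}$, in $\cU_{\pi/2}\cap\cV_\pi$ and in $\cU_\pi\cap\cV_{\pi+\theta}$. In the middle case both terms are nonnegative.

In the first case, factor $T^\eta$ twice as $G\to N\to G'$ with $G,G'\in\cE\cap\cU_\theta\cap\cV_{\pi/2}$. Let $I$ be the image of $G\to G'$ in $\cA_0$. It lies in the same category, so $\cos\theta\,\ell_0(I)\ge\sin\theta\,\ell_{\pi/2}(I)$. It is a subquotient of $N$ in $\cA_0$, so $\ell_0(I)\le\ell_0(N)$. The map $T^{2\eta}$ on $N$ factors through $I$, so $\ell_{\pi/2}(N)\le\liminf_{\eta\to0}\ell_{\pi/2}(I)$. Hence $d_\theta(N)\ge0$. In the last case use the image in $\cA_{\pi/2}$ and exchange the two lengths. The angles in $(\pi/2,\pi)$ follow by rotation.

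\emph{Step 4: proof of} (c). Let $W$ be a lens between uniformly convex functions. Its slices are again of this kind, so $W\in\cU_\fa$. The rotation $R_m(-\alpha)$, $0\le\alpha\le\pi/2$, keeps both gradient graphs graphical. Hence $R_m(-\pi/2)W$ is the lens between the partial Legendre transforms, and its slices are uniformly convex in $x'$. So $W\in\cU_\fb$.

In the concave case, $W\in\cV_\fa$, and $R_m(\pi/2)W$ is a lens with uniformly concave slices. Since $R_m(-\pi)$ is a reflection followed by $[-1]$, we get $W\in\cV_\fb$. Now use \eqref{order}.

\emph{Step 5: invariance under $SU(m)$.} We first record a form of the Lewy--Stampacchia inequality. Let $A\to G\to B$ be a triangle. Suppose that, for small $h\le h'$,
\begin{equation}\label{LS}
Q_A(h,h')\in\cU_{\theta-1},\qquad Q_B(h,h')[-1]\in\cV_{\theta+1}.
\end{equation}
For the structure $\ft_{\theta-\pi/2}$, the first object lies in degrees $\le0$ and the second in degrees $\ge0$. So $\tau_{<-1}Q_A=\tau_{<-1}Q_G$ and $H^{-1}Q_A\subset H^{-1}Q_G$. Thus $A$ has bounded defect if the $Q_G$ are tame and satisfy \eqref{morse}.

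Let $\cE^\circ\supset\cC$ consist of the tame objects that satisfy \eqref{morse}, for each $g$, whenever $\|h\|_*$ and $\|h'\|_*$ are small enough. For $G\in\cE^\circ$, the truncation triangle satisfies \eqref{LS} with $\theta=0$, by \eqref{bayer}. By Lemma \ref{volume}(3) on a large ball, the truncations of $\ft$ preserve $\cE^\circ$. Each $F\in\cE^\circ$ is a retract of $Q_F(0,a\beta)$ for a wide cutoff $\beta$, so every $\ell_g(F)$ is finite.

We claim that $\chi_g(F)$ is a linear function of $D_g$. Lemma \ref{pencil}, applied to conjugates of the standard structure, shows that it is linear along each pencil of Lagrangian planes with a common hyperplane. On graphs of symmetric matrices $(M_{ij})$ it is therefore affine in all rank one directions, and so it is a polynomial. Such polynomials form a $GL(m)$-module. The highest weight vectors among all polynomials are the products of leading principal minors, and such a product is affine in $M_{11}$ only if it has at most one factor. So the function is a combination of minors, that is, linear in $D_g$. The remaining planes are reached by pencils. This proves the claim.

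Thus $\ft$ and $g\ft$ have the same $\chi$ on $\cE^\circ$ for $g\in SU(m)$. For $g$ near the identity, \eqref{bayer} and Lemma \ref{unique} give $g\ft=\ft$. This proves (a), since $SU(m)$ is connected.
\end{proof}

\begin{corollary}\label{smooth}
Let $F$ be simple along one smooth sheet over a chart, with phase $\theta$ at the centre, and let $\kappa>0$. If $h\le h'$ have sufficiently small support and norms, then $Q_F(h,h')\in\cU_{\theta-\kappa}\cap\cV_{\theta+\kappa}$.
\end{corollary}

\begin{proof}
A small positive rotation of all coordinates makes a lens with small Hessians uniformly convex, and a small negative one makes it uniformly concave. Apply (a) and (c).
\end{proof}

\section{Proof of main result}

\noindent{\bf Proof of Theorem \ref{main}.}
Fix a small $\ep>0$ and put $l=\ep^{-2}$. Extend $\theta_L$ to a smooth function on $X$. Let $0\le\varrho(z)\le1$ equal one for $|z|\le1$ and vanish for $|z|\ge2$. We prescribe the phase
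$$f=y/\ep+\varrho(z)\theta_L\quad\text{on }Y=X\times\C.$$

Choose $u$ as in Proposition \ref{obstacle}, with $I$ starting at $x=0$ and $|u'|\le1$, such that
$$u''\le u'/\ep+\ep^2\ \text{ on }[0,\tfrac12],\qquad u'=\ep(1+\max|\theta_L|)\ \text{ on }[\tfrac12,2l].$$
This is possible because $u'$ may grow like $e^{x/\ep}$. Let $\gamma_\pm\subset\C$ be the graphs of $\pm u'$ over $\bar I$, oriented by $x$. For $0<x\le2l$, the phase of $\gamma_+\times L$ is at most $f+\ep^2$, and that of $\gamma_-\times L$ is at least $f-\ep^2$. For $x\ge\frac12$ the terms $\ep^2$ can be omitted. Let $E$ be the corresponding obstacle, and let $T^a$ kill $E$.

\emph{Step 1: the obstacle problem.} Let $K$ be the product of $X$ with a very large disc, and let $C_0$ be large compared with $\sup|\nabla f|$ and the constant in Lemma \ref{charts}. Consider all objects of $\cU_{f(q)+C_0r}\cap\cT_{B_r}$, in all charts with centre $q$, for $r\ll r_0$ and with the ball contained in $K$. They generate an accessible t-structure on $\cD_K$, which is invariant under the $T_c$.

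Let $A\to G\to B$ be a truncation triangle for it. Take a chart with centre $p$ and a small ball $B_\rho$ inside $K$. For $h\le h'$ supported in $B_\rho$ with $\|h\|_*,\|h'\|_*\le c$, we claim that
\begin{equation}\label{twosided}
Q_A(h,h')\in\cU_{f(p)-C_0\rho-mc},\qquad Q_B(h,h')[-1]\in\cV_{f(p)+C_0\rho+mc}.
\end{equation}

The first inclusion is preserved by colimits and extensions, so it suffices to check it on a generator. If the ball of the generator misses $B_\rho$, the cone is zero. Otherwise Lemma \ref{charts}, Proposition \ref{local}(a) and \eqref{bayer} put the generator in $\cU_{f(p)-C_0\rho}$ in the chart at $p$. Then \eqref{bayer} gives the inclusion.

For the second inclusion, let $A'$ be the truncation of $Q_B(h,h')[-1]$ that lies in $\cU_{f(p)+C_0\rho+mc}$. It lies over $B_\rho$, since this ball is convex. So $\phi_h^{-1}A'$ and $\phi_{h'}^{-1}A'$ are generators, and $\Hom(A',Q_B(h,h')[-1])=0$. Hence $A'=0$.

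\emph{Step 2: finiteness.} Fix $\rho$ and $c$ with $C_0\rho+mc\le1$. Fix $\eta$ as in Lemma \ref{volume}, for $B=B_\rho$ and $B'=B_{\rho/2}$. None of these depends on $K$. Let $A_s$ be the truncation of $E/T^s$ for $0\le s\le a$. By \eqref{twosided}, \eqref{LS} and \eqref{morse}, it has bounded defect on every such ball in $K$. The defect is zero on balls that miss $X\times\gamma_\pm$. We have $A_0=0$, and $A_s$, $A_{s'}$ are $|s-s'|$-interleaved.

Suppose that the cones $Q_{A_s}(h,h')$ with norms at most $c$ are tame on all balls $B_\rho$ centred in a region $O$. Let $|s-s'|\le\eta/4$. Then Lemma \ref{volume}(1) shows that the cones of $A_{s'}$ are tame for sufficiently small Hamiltonians supported in the half balls.

Any other cone on a ball $B_\rho$ is a finite extension of Hamiltonian images of such cones. To see this, split $h'-h$ into small pieces $h_1$ with small supports, and use $\phi_{h_0+h_1}=\phi_{h_0}\psi$, where $\psi$ is generated by $h_1$ composed with the flow of $h_0$. So the hypothesis passes from $s$ to $s'$ on the region $O$ shrunk by $3\rho$. Away from $X\times\gamma_\pm$, the same argument works with ``zero'' in place of ``tame''.

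After about $4a/\eta$ steps we reach $A_a$. The truncation $A$ of $E$ is a summand of it, up to $T_a$. So there is a distance $\Delta$, independent of $K$, with the following property. At distance more than $\Delta$ from $\partial K$, the object $A$ satisfies the hypotheses of Lemma \ref{current}, and there $[A]$ is supported within distance $\Delta$ of $X\times\gamma_\pm$. For large $K$, $[A]$ is therefore a compactly supported Lagrangian integral cycle. Put
$$Z=[A]+[\gamma_-\times L].$$
Its boundary in $\{x<2l\}$ is $-[\{0\}\times L]$.

\emph{Step 3: the phase of $Z$.} Let $A\to E\to B$ be the truncation triangle, and consider $Q_B[-1]\to Q_A\to Q_E$ for $\ep'h$, with $\ep'\to0$, on a small ball about $p$. Let $\kappa>0$ denote a number that tends to zero with the radius.

Off $\gamma_\pm\times L$ we have $Q_E=0$, so \eqref{twosided} gives $Q_A\in\cU_{f(p)-\kappa}\cap\cV_{f(p)+\kappa}$. Thus $Q_A$ lies in $\cA_\theta$, and $\chi_\theta(Q_A)\ge0$, for all $\theta$ between $f(p)+\kappa-\pi$ and $f(p)-\kappa$. By \eqref{defcur}, $Z$ is nonnegative on all the forms $h\im(e^{-i\theta}dz)$ with $h\geq0$ and these $\theta$. Hence its oriented tangent planes have phase $f$ there.

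On $\gamma_+\times L$ with $0<x<2l$, Corollary \ref{smooth} and \eqref{twosided} give
$$Q_A\in\cU_{f(p)-\kappa}\cap\cV_{f(p)+\ep^2+\kappa}.$$
On $\gamma_-\times L$ they give
$$Q_B[-1]\in\cU_{f(p)-\ep^2-\kappa}\cap\cV_{f(p)+\kappa},$$
and there $\chi(Q_B[-1])=\chi(Q_A)-\chi(Q_E)$ computes $Z$, by \eqref{euler}. Again $\ep^2$ can be omitted for $x>\frac12$. Finally, $Z$ has no mass on $X\times\{0\}$, which contains no Lagrangian $m$-plane.

So the phase $\theta$ of $Z$ equals $f$ almost everywhere, with two exceptions. Over $\gamma_\pm\cap\{x\le\frac12\}$ we have only $|\theta-f|\le\ep^2$, and over $\gamma_\pm\cap\{x\ge2l\}$ we have no information.

\emph{Step 4: monotonicity.} Let $\mu=\|Z\|$, and let $\nabla$ be the gradient along $Z$. On a Lagrangian plane of phase $\theta$,
$$|\nabla x|^2+|\nabla y|^2=1,\qquad dg\wedge\Omega=e^{i\theta}\langle\nabla g,\nabla\bar z\rangle\,d\mathrm{vol},$$
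where the pairing is complex bilinear. As $\Omega$ is closed, every function $g$ that vanishes near the second exceptional set satisfies
\begin{equation}\label{stokes}
\int e^{i\theta}\langle\nabla g,\nabla\bar z\rangle\,d\mu=-\int_Lg(\cdot,0)\,e^{i\theta_L}\,d\mathrm{vol}.
\end{equation}

Let $\Psi(y)$ be monotone and supported in $y\geq3$, or in $y\leq-3$. The imaginary part of \eqref{stokes} for $g=e^{-x/\ep-if}\Psi$ shows that $\nabla y=0$ in $\{|y|>3\}$. The real part for $g=xe^{-if}\Psi$ then shows that $\mu$ vanishes there.

Fix $\lambda\in\R$, and put $w=x-\lambda y$ and $b=3+3|\lambda|$. Let $\zeta(w)$ be constant for $w\le-b$, equal to $1-\sqrt\ep\,w$ on $[-b,b]$, linear on $[b,l]$, and zero beyond $l$. Apply \eqref{stokes} to smoothings of $g=(1-i\lambda)\zeta(w)e^{(\lambda-i)f}$, and take real parts. We get
$$\int e^{\lambda f}\Bigl(-\zeta'|\nabla w|^2+(1+\lambda^2)\zeta\langle\nabla f,\nabla y\rangle+\mathrm{err}\Bigr)d\mu=\int_Le^{\lambda\theta_L},$$
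where $|\mathrm{err}|\le C_\lambda\ep$, and $\mathrm{err}=0$ for $|z|>1$.

For $|z|\le2$ we have
$$\langle\nabla f,\nabla y\rangle\ge|\nabla y|^2/2\ep-C\ep,\qquad -\zeta'=\sqrt\ep,\qquad |\nabla w|^2+|\nabla y|^2\ge c_\lambda>0.$$
So the integrand is nonnegative there when $\ep$ is small. Elsewhere $f=y/\ep$, and it is nonnegative as well.

Restrict the integral to $Y_\ep=\{x\in I_\ep\}$, where $I_\ep=[l^{1/2},l-l^{3/4}]$. There $\zeta\ge\sqrt\ep/2$. As $\ep\to0$ we obtain
\begin{equation}\label{final}
\frac1l\int_{Y_\ep}e^{\lambda f}d\mu\le(1+o(1))\int_Le^{\lambda\theta_L},\qquad
\frac1l\int_{Y_\ep}|\nabla f|^2d\mu=\int_{Y_\ep}|\nabla y|^2d\mu\le C\sqrt\ep.
\end{equation}

\emph{Step 5: the limit.} Let $\Theta=[\min\theta_L,\max\theta_L]$, and let $\bar f$ be the nearest point to $f$ in $\Theta$. Taking $|\lambda|$ large in \eqref{final} shows that $f-\bar f\to0$ in measure with respect to $l^{-1}\mu|_{Y_\ep}$.

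Slice $Z$ by $x\in I_\ep$, and push the slice to $X\times\Theta$ by the projection to $X$ and $\bar f$. This gives integral $n$-cycles $Z_x$ homologous to $L$. Let $s$ be the coordinate on $\Theta$ and put $\varphi=\re(e^{-is}\Omega)$, a form of comass one. The coarea formula and \eqref{final} give
$$\frac1l\int_{I_\ep}\mathbf M(Z_x)\,dx\le\frac1l\int_{Y_\ep}(1+|\nabla f|)\,d\mu\le\frac{\mu(Y_\ep)}l+o(1)\le\Vol(L)+o(1),$$
$$\frac1l\int_{I_\ep}Z_x(\varphi)\,dx=\frac1l\int_{Y_\ep}\re\bigl(e^{i(f-\bar f)}\langle\nabla x,\nabla\bar z\rangle\bigr)d\mu=\frac{\mu(Y_\ep)}l-o(1).$$
So we can choose slices with $\mathbf M(Z_x)\le\Vol(L)+o(1)$ and $\mathbf M(Z_x)-Z_x(\varphi)=o(1)$. By the Federer--Fleming theorem a subsequence converges to an integral cycle $S$ homologous to $L$, with
$$\mathbf M(S)=S(\varphi)\le\Vol(L).$$

Thus almost every tangent plane of $S$ is tangent to a level $X\times\{s\}$, and is special Lagrangian of phase $s$. In particular $ds$ vanishes on $S$, so the restriction of $S$ over any interval of $\Theta$ is a cycle. If the interval is shorter than $\pi/2$ and the restriction is nonzero, its projection to $X$ has a nonzero period of $\Omega$. It is then homologically nontrivial, so its mass is at least a positive constant depending only on $X$. Therefore $S$ lies over finitely many values $\theta_j\in\Theta$, and its pieces are the required cycles $S_j$. \qed

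\medskip
\noindent{\bf Proof of Corollary \ref{cor}.}
Each $S_j$ is homologically nontrivial, so under the hypothesis of (1) we have $N=1$. For odd $n$, the vanishing cycles of a Lefschetz pencil generate $H_n(X;\Z)$. By Moser's theorem they are represented by spheres that are Lagrangian for $\omega$. Applying Theorem \ref{main} to them gives (2). \qed

\end{document}
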